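\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\ta}{\theta}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C_\infty}
\newcommand{\Kb}{\overline K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\wt}{wt}

\title{Algebraic Relations between Values\\ of Hypergeometric Functions over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thakur's hypergeometric functions are analogues over $\F_q(\ta)$ of the classical series ${}_rF_s$. We determine all algebraic relations between the values of the entire ones at algebraic points, and show that no further relations arise when periods of $t$-motives are allowed as coefficients. As applications, we prove that every such value at a non-zero algebraic point is transcendental, which removes the restriction on the point in a theorem of Thakur, Wen, Yao and Zhao, and we give an explicit transcendence basis for the field generated by these values.
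\end{abstract}

\section{Introduction}

The Siegel--Shidlovskii theorem reduces the algebraic independence of values of entire hypergeometric series to the algebraic independence of the functions themselves, see, e.g., \cite{bbh,sh}. Analogues of these series in positive characteristic were introduced by Thakur \cite{t1,t2}. Let $K=\F_q(\ta)$, write $\ta_n=\ta^{q^n}$ for $n\in\mathbb Z$, and put
\begin{gather*}
D_n=\prod_{i=0}^{n-1}(\ta_n-\ta_i),\qquad (a)_n=\prod_{i=1-a}^{n-1}(\ta_n-\ta_i).
\end{gather*}
For positive integers $a_i$ and $b_j$, Thakur's function is
\begin{gather}\label{hyp}
{}_rF_s(a_1,\dots,a_r;b_1,\dots,b_s;z)=\sum_{n=0}^\infty\frac{(a_1)_n\dotsm(a_r)_n}{D_n\,(b_1)_n\dotsm(b_s)_n}\,z^{q^n}.
\end{gather}
It is entire when $r\leq s$ and has a finite radius of convergence in the balanced case $r=s+1$. Thakur, Wen, Yao and Zhao \cite{twyz} proved that an entire function \eqref{hyp} has a transcendental value at a non-zero algebraic point $\alpha$, provided that $K(\alpha)$ has fewer than $q$ places at infinity. Our purpose is to remove this condition and, beyond that, to find all algebraic relations between such values.

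More has been known for a few particular functions. The series ${}_0F_0$ is the Carlitz exponential $\exp_C$. Its values at non-zero algebraic points are transcendental by a theorem of Wade \cite{w}, and the analogue of the Lindemann--Weierstrass theorem is due to Thiery \cite{th}. Denis studied the values of the Bessel--Carlitz functions \cite{d2}, and Li \cite{li} showed for certain further functions \eqref{hyp} that at least one of several values is transcendental. For balanced series, Harada \cite{h} obtained transcendence and linear independence results by interpreting the values as periods. As far as we know, the transcendence of a general entire series \eqref{hyp} at a general algebraic point has remained open.

In Section~\ref{main} we prove our main result, Theorem~\ref{mt}. It concerns a class of entire series that contains the functions ${}_rF_s(\alpha z^{s+1-r})$, and states that all relations between their values at $z=1$ come from additive relations between the functions. This holds even over a field $\cP$ that contains all periods of Anderson $t$-motives, and hence the Carlitz period, logarithms, zeta values and gamma values. (The corresponding statement over $\mathbb Q$ would include the algebraic independence of $e$ and $\pi$.) Section~\ref{app} contains the applications. In Section~\ref{first} we deduce the transcendence theorem for \eqref{hyp} (Theorem~\ref{tt}) and give a transcendence basis for the field generated by the values of all entire functions \eqref{hyp} at all algebraic points (Theorem~\ref{bt}). In Section~\ref{second} we treat Thakur's second family of hypergeometric functions, with parameters in $K$.

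The proof is a variant of Mahler's method \cite{m}. That this method applies to periods in positive characteristic was observed by Denis \cite{d3}, see also Fernandes \cite{f}. Two devices that we use go back to work on Mahler functions in characteristic zero by Kubota \cite{k}, Loxton and van der Poorten \cite{lp}, and Adamczewski and Faverjon \cite{af}. One is to treat partial sums as additional variables, and the other is to iterate different transformations a different number of times. What brings entire series within reach is that the tail after $n$ terms is a power series in $1/D_n$, whose coefficients have height $O(q^n)$. This is negligible compared with the height of $D_n$, which is of order $nq^n$.

The values of balanced series belong to $\cP$. We therefore show that they do not interact with the values of entire series, but we do not study their relations with each other.

\section{Preliminaries}

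\subsection{Rational sequences}

Let $q$ be a power of the prime $p$. We write $K_\infty=\F_q((1/\ta))$, and $\C$ for the completion of an algebraic closure of $K_\infty$, with $|\ta|=q$. The algebraic closure of $K$ in $\C$ is denoted $\Kb$. Logarithms are taken to base $q$, so that $\log|D_n|=nq^n$. We will often use the identity
\begin{gather}\label{ds}
D_{n+k}=D_n^{q^k}\prod_{i=0}^{k-1}(\ta_{n+k}-\ta_i).
\end{gather}
If $R$ is a matrix, a rational function or a power series, then $R^{(n)}$ is obtained by raising its entries or coefficients to the power $q^n$.

\begin{Definition}
A \emph{Frobenius sum} is a sequence of the form
\begin{gather}\label{fs}
U(n)=\lambda_1\mu_1^{q^n}+\dots+\lambda_l\mu_l^{q^n},\qquad \lambda_j,\mu_j\in\Kb.
\end{gather}
A sequence $(H(n))_{n\geq 0}$ in $\Kb$ is \emph{rational} if there are Frobenius sums $U$ and $V$ such that $V(n)\neq 0$ and $H(n)=U(n)/V(n)$ for all large $n$.
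\end{Definition}

We say that $H$ is defined over a finite extension $L$ of $K$ if $L$ contains all $H(n)$ and all the numbers $\lambda_j$, $\mu_j$ that occur in $U$ and $V$. Such a field always exists. We recall Moore's lemma \cite[Section~1.3]{g}: if the $\mu_j$ are linearly independent over $\F_q$ and \eqref{fs} vanishes for $l$ consecutive values of $n$, then all $\lambda_j$ vanish.

Given a finite extension $L\subset\Kb$ of $K$, we normalize its absolute values $|\cdot|_v$ so that the product formula holds and one of them is $|\cdot|$. The height of a finite family $a=(a_i)$ in $L$ is
\begin{gather*}
h(a)=\sum_v\log\max\big(1,\max_i|a_i|_v\big).
\end{gather*}
The height of a matrix or a polynomial is that of the family of its entries or coefficients. Since all the absolute values are ultrametric, the height of a sum or product of numbers or matrices is at most the sum of their heights. Moreover,
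\begin{gather}\label{hp}
h(P(a))\leq h(P)+\deg(P)\,h(a)
\end{gather}
for a polynomial $P$ in several variables over $L$. The product formula gives Liouville's inequality
\begin{gather}\label{liou}
\big|\log|a|\big|\leq h(a)=h(1/a),\qquad a\in L^\times.
\end{gather}
In particular, if $H$ is a rational sequence, then
\begin{gather}\label{hb}
h(H(n))=O(q^n),\qquad |H(n)|\leq q^{O(q^n)},\qquad h(D_n)=O(nq^n).
\end{gather}

\subsection{Local expansions}\label{loc}

Let $L\subset\Kb$ be a finite extension of $K$. Its closure $LK_\infty$ in $\C$ is a local field $\F_Q((\pi))$, where $Q=q^\nu$ and the uniformizer $\pi$ is chosen in $L$. We always assume that $\F_Q\subset L$. This can be arranged by adjoining $\F_Q$, which does not change the closure.

For $\mu\in\F_Q((\pi))$, let $\hat\mu(x)\in\F_Q((x))$ be the series with $\hat\mu(\pi)=\mu$. It converges for $0<|x|<1$. Writing $\pi_n=\pi^{q^n}$, we have
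\begin{gather}\label{hat}
\mu^{q^n}=\hat\mu(\pi_n),\qquad \nu\mid n.
\end{gather}

Let $\mathcal B\subset L((x))$ be the ring of finite sums $\sum_j\lambda_j\hat\mu_j(x)$ with $\lambda_j,\mu_j\in L$. Let $\mathcal B_\infty$ be defined in the same way, but with $\lambda_j\in\C$. We denote the fraction fields of these rings by $\mathcal R\subset\mathcal R_\infty$. By \eqref{hat}, if $u\in\mathcal B$ and $\nu\mid n$, then
\begin{gather}\label{bh}
u(\pi_n)\in L,\qquad h(u(\pi_n))=O(q^n).
\end{gather}

We call a Laurent series \emph{convergent} if it converges in some punctured disc around $0$. Such series form a field. Near $0$, a non-zero convergent series has the same absolute value as its lowest term. Hence, if $u\in\mathcal R_\infty$ is non-zero, then $u(\pi_n)$ is defined and non-zero for large $n$, and
\begin{gather}\label{bs}
\log|u(\pi_n)|=O(q^n).
\end{gather}

We will also use that Laurent series with coefficients in a field, which are algebraically independent over that field, remain so over any larger field of coefficients. Indeed, a relation of given degree amounts to a system of linear equations over the smaller field.

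\subsection{Periods}

Following \cite{abp}, let $\mathbb E$ be the ring of power series $\sum_i a_it^i\in\Kb[[t]]$ that converge on all of $\C$ and whose coefficients generate a finite extension of $K_\infty$.

\begin{Definition}\label{pd}
Let $\cP$ be the algebraic closure in $\C$ of the field generated over $K$ by the following numbers.
\begin{enumerate}
\item[(i)] The entries of $\Psi(\ta)$, where $\Psi$ is a square matrix over $\mathbb E$ with $\det\Psi(\ta)\neq0$, such that $\Psi^{(-1)}=\Phi\Psi$ for a matrix $\Phi$ over $\Kb[t]$ whose determinant is a non-zero constant times a power of $t-\ta$.
\item[(ii)] The sums $\sum_{n\geq0}H(n)$, where $H$ is a rational sequence tending to $0$.
\end{enumerate}
\end{Definition}

The period matrix of a rigid analytically trivial Anderson $t$-motive over $\Kb$ is the inverse of a matrix $\Psi(\ta)$ as in (i), see \cite{abp,p}. Thus, $\cP$ contains the Carlitz period and all Carlitz logarithms of algebraic numbers \cite{p}, the zeta and multizeta values \cite{at}, and the special values of the geometric and arithmetic gamma functions \cite{abp,cpty}. Our main theorem depends only on the following property of $\cP$, which is in essence Denis' observation that periods are values of Mahler functions.

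\begin{Lemma}\label{pl}
Any finite set of generators from Definition~$\ref{pd}$ occurs among the entries of an invertible matrix $\Omega$ over $\C$ with the following property. For every sufficiently large field $L$ as in Section~$\ref{loc}$, there are invertible matrices $A_n$ over $L$ with $h(A_n)=O(q^n)$, and a matrix $\Theta(Z)$ of convergent Laurent series with coefficients in $L$, such that
\begin{gather}\label{om}
\Omega=A_n\Theta(\pi_n)
\end{gather}
for all large multiples $n$ of $\nu$.
\end{Lemma}

\begin{proof}
By forming block diagonal matrices, we reduce to a single matrix $\Psi$ or a single sequence $H$.

In case (i), let $\Omega=\Psi(\ta)$. Assume that $L$ contains the coefficients of $\Phi$ and that $LK_\infty$ contains those of $\Psi$. Iterating $\Psi=\Phi^{(1)}\Psi^{(1)}$ gives
\begin{gather*}
\Omega=A_n\Psi^{(n)}(\ta),\qquad A_n=\Phi^{(1)}(\ta)\dotsm\Phi^{(n)}(\ta).
\end{gather*}
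The $j$th factor of $A_n$ is invertible and has height $O(q^j)$, so $h(A_n)=O(q^n)$. If $\sum_ia_it^i$ is an entry of $\Psi$, let $\sum_i\hat a_i(Z)\ta^i$ be the corresponding entry of $\Theta$. As $\Psi$ is entire, the order of $\hat a_i$ grows faster than any multiple of $i$. The sum is therefore a Laurent series with coefficients in $\F_Q[\ta]$, and it converges for $0<|Z|<1$. Now \eqref{om} follows from \eqref{hat}.

In case (ii), assume that $H$ is defined over $L$. By \eqref{hat}, there is $u\in\mathcal R$ with
\begin{gather*}
u(\pi_n)=H(n)+H(n+1)+\dots+H(n+\nu-1)
\end{gather*}
for all large multiples $n$ of $\nu$. Since these numbers tend to $0$, the series $u$ contains only positive powers. Then $T(Z)=\sum_{i\geq0}u\big(Z^{Q^i}\big)$ is a convergent power series over $L$, and $T(\pi_n)=\sum_{j\geq n}H(j)$. We may take
\begin{gather*}
\Omega=\begin{pmatrix}1&\sum_{j\geq0}H(j)\\0&1\end{pmatrix},\qquad
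A_n=\begin{pmatrix}1&\sum_{j<n}H(j)\\0&1\end{pmatrix},\qquad
\Theta=\begin{pmatrix}1&T\\0&1\end{pmatrix}.
\end{gather*}
The height bound follows from \eqref{hb}.
\end{proof}

\section{Algebraic relations for entire series}\label{main}

\subsection{General form of the relations}

By an \emph{$E$-series} we mean a power series
\begin{gather}\label{es}
f(z)=\sum_{n=0}^\infty\frac{H(n)}{D_n^e}\,z^{eq^n},
\end{gather}
where $e$ is a positive integer and $H$ is a rational sequence. By \eqref{hb}, it is entire. A polynomial in $Y=(Y_1,\dots,Y_m)$ is called \emph{additive} if it is a linear combination of the monomials $Y_i^{p^a}$, $a\geq0$. In our main result, the exponent $e$ may vary from one series to another.

\begin{Theorem}[relations between values of $E$-series]\label{mt}
Let $f_1,\dots,f_m$ be $E$-series. The ideal of all polynomials in $\cP[Y_1,\dots,Y_m]$ that vanish at $(f_1(1),\dots,f_m(1))$ is generated by the elements
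\begin{gather*}
P(Y_1,\dots,Y_m)-u(1),
\end{gather*}
where $P$ runs through the additive polynomials over $\Kb$ for which $u(z)=P(f_1(z),\dots,f_m(z))$ is a polynomial in $z$. Moreover,
\begin{gather}\label{td}
\trdeg_{\cP}\cP\big(f_1(1),\dots,f_m(1)\big)=\trdeg_{\Kb(z)}\Kb\big(z,f_1(z),\dots,f_m(z)\big).
\end{gather}
\end{Theorem}

Since the generators have coefficients in $\Kb$, the theorem also holds with $\cP$ replaced by $\Kb$. In that form, \eqref{td} is an analogue of the Siegel--Shidlovskii theorem, and the first statement is an analogue of its refinement by Beukers \cite{b}.

We will deduce Theorem~\ref{mt} from two lemmas. The first one is purely formal. For additive functions it is a classical theorem of Artin \cite[Chapter~VI, \S12]{l2}.

\begin{Lemma}\label{fl}
Let $\mathcal E$ be a finite set of positive integers prime to $p$. Let $g_1,\dots,g_l\in\Kb[[z]]$ contain only powers $z^{ep^n}$ with $e\in\mathcal E$ and $n\geq0$. Assume that $P(g_1,\dots,g_l)$ is not a polynomial for any non-zero additive polynomial $P$ over $\Kb$. Then $g_1,\dots,g_l$ are algebraically independent over $\Kb(z)$.
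\end{Lemma}

The second lemma contains the arithmetic.

\begin{Lemma}\label{al}
If the $E$-series $f_1,\dots,f_m$ are algebraically independent over $\Kb(z)$, then the numbers $f_1(1),\dots,f_m(1)$ are algebraically independent over $\cP$.
\end{Lemma}

We also need a simple observation. Let $g$ be an entire series that is not a polynomial, and let $P$ be a non-constant polynomial in one variable. Then
\begin{gather}\label{np}
P(g(z))\ \text{is not a polynomial.}
\end{gather}
Indeed, the Gauss norm $\|g\|_R$ on the disc of radius $R$ grows faster than any power of $R$, and $\|P(g)\|_R$ is a constant times $\|g\|_R^{\deg P}$ when $R$ is large.

\begin{proof}[Proof of Theorem~$\ref{mt}$]
The additive polynomials in one variable over $\Kb$ form a ring under composition. As $\Kb$ is perfect, this ring is left and right Euclidean, so its finitely generated torsion-free modules are free \cite[Sections~1.6 and~5.4]{g}. The ring acts on the entire series over $\Kb$ modulo polynomials, and this module is torsion-free by \eqref{np}. Choose a basis $g_1,\dots,g_l$ for the submodule generated by $f_1,\dots,f_m$. We may then write
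\begin{gather}\label{fg}
g_j=Q_j(f_1,\dots,f_m),\qquad f_i=P_i(g_1,\dots,g_l)+u_i(z),
\end{gather}
with $Q_j$ and $P_i$ additive and $u_i\in\Kb[z]$.

By Lemma~\ref{fl}, the $g_j$ are algebraically independent over $\Kb(z)$. Thus, the right-hand side of \eqref{td} equals $l$, and by Lemma~\ref{al} the left-hand side is at least $l$. By \eqref{fg}, the numbers $f_i(1)$ generate the same field as the $l$ numbers $g_j(1)$. Hence the latter are algebraically independent over $\cP$, and \eqref{td} holds.

The polynomials
\begin{gather*}
Y_i-P_i\big(Q_1(Y),\dots,Q_l(Y)\big)-u_i(1),\qquad 1\leq i\leq m,
\end{gather*}
are among the generators in the theorem, all of which clearly vanish at $(f_1(1),\dots,f_m(1))$. Modulo these $m$ polynomials, any element of $\cP[Y]$ is congruent to one of the form $N(Q_1(Y),\dots,Q_l(Y))$. If the element vanishes at $(f_1(1),\dots,f_m(1))$, then $N(g_1(1),\dots,g_l(1))=0$, so $N=0$.
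\end{proof}

\subsection{Independence of the functions}

We prove Lemma~\ref{fl} by extracting a coefficient whose exponent has widely separated digits in base $p$.

\begin{proof}[Proof of Lemma~$\ref{fl}$]
Suppose that the $g_j$ satisfy a non-trivial relation over $\Kb[z]$. Expanding its exponents in base $p$, we write it as
\begin{gather*}
\Phi(z,u_1,\dots,u_M)=0,
\end{gather*}
where $u_1,\dots,u_M$ are finitely many of the series $g_j^{p^a}$, and the polynomial $\Phi\neq0$ has degree less than $p$ in each of the last $M$ variables. Let $\delta\geq1$ be its total degree in these variables and $B$ its degree in $z$. Choose $b$ so that the coefficient of $z^b$ in $\Phi$ has a non-zero homogeneous part $\Phi_b$ of degree $\delta$.

For $v_1,\dots,v_\delta\in\Kb^M$, let $\beta(v_1,\dots,v_\delta)$ be the coefficient of $t_1\dotsm t_\delta$ in $\Phi_b(t_1v_1+\dots+t_\delta v_\delta)$. The values of this multilinear form on standard basis vectors are the coefficients of $\Phi_b$, multiplied by factorials of integers less than $p$. Hence $\beta\neq0$.

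Let $c(e,n)\in\Kb^M$ be the vector of coefficients of $z^{ep^n}$ in $u_1,\dots,u_M$. By hypothesis, for every $n_0$ the vectors $c(e,n)$ with $e\in\mathcal E$ and $n\geq n_0$ span $\Kb^M$. Fix an integer $\gamma$ with $p^\gamma>B+\delta\max\mathcal E$. We can then choose pairs $(e_1,n_1),\dots,(e_\delta,n_\delta)$, one after the other, so that
\begin{gather}\label{be}
n_1>2\gamma,\qquad n_{i+1}>n_i+2\gamma,\qquad \beta\big(c(e_1,n_1),\dots,c(e_\delta,n_\delta)\big)\neq0.
\end{gather}

Put $N=b+\sum_ie_ip^{n_i}$, and consider any representation
\begin{gather*}
N=b'+\sum_{j=1}^{\delta'}e_j'p^{n_j'},\qquad 0\leq b'\leq B,\quad \delta'\leq\delta,\quad e_j'\in\mathcal E.
\end{gather*}
The digit of $N$ in position $n_i$ is non-zero, since $p\nmid e_i$. The terms with $n_j'>n_i$ do not affect this digit. The sum of $b'$ and the terms with $n_j'\leq n_i-\gamma$ is less than $p^{n_i}$. Hence some $n_j'$ lies in the interval $(n_i-\gamma,n_i]$. These $\delta$ intervals are disjoint, so $\delta'=\delta$ and, after reordering, $n_i-\gamma<n_i'\leq n_i$ for all $i$.

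Now the non-zero digits of $e_ip^{n_i}$ and $e_i'p^{n_i'}$ lie in the range $[n_i-\gamma,n_i+\gamma)$, and those of $b$ and $b'$ lie in $[0,\gamma)$. As these ranges are disjoint, $b'=b$ and $e_i'p^{n_i'}=e_ip^{n_i}$. Since $e_i$ and $e_i'$ are prime to $p$, this gives $(e_i',n_i')=(e_i,n_i)$. It follows that the coefficient of $z^N$ in $\Phi(z,u_1,\dots,u_M)$ is the non-zero number in \eqref{be}, a contradiction.
\end{proof}

\subsection{Independence of the values}

We turn to Lemma~\ref{al}. Let $f_i$ be given by \eqref{es} with $H=H_i$ and $e=e_i$, and write
\begin{gather*}
y_i=f_i(1),\qquad S_i(n)=\sum_{j<n}\frac{H_i(j)}{D_j^{e_i}}.
\end{gather*}

\begin{proof}[Proof of Lemma~$\ref{al}$]
Suppose that the $y_i$ are algebraically dependent over $\cP$. They are then dependent over $K(\Omega)$, where $\Omega$ is a matrix as in Lemma~\ref{pl}. Fix a field $L$ for which that lemma applies and over which all $H_i$ are defined. With $\rho=\trdeg_LL(\Omega)$, our assumption gives
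\begin{gather}\label{ass}
\trdeg_LL(y_1,\dots,y_m,\Omega)\leq m+\rho-1.
\end{gather}
Throughout the proof, $n$ is a large multiple of $\nu$.

\medskip\noindent\emph{Step 1: the partial sums.}
By \eqref{ds}, the tail of $f_i$ is
\begin{gather}\label{tail}
\sum_{j\geq n}\frac{H_i(j)}{D_j^{e_i}}z^{e_iq^j}=\sum_{k=0}^\infty c_{ik}(\pi_n)\bigg(\frac{z^{q^n}}{D_n}\bigg)^{e_iq^k},\qquad
c_{ik}(\pi_n)=\frac{H_i(n+k)}{\prod_{j=0}^{k-1}(\ta_{n+k}-\ta_j)^{e_i}}.
\end{gather}
Here, $c_{ik}\in\mathcal R$ is obtained by writing the last expression as a quotient of Frobenius sums in $n$ and applying \eqref{hat}. Its denominator is non-zero at $\pi_n$ for all $n$ beyond a bound that does not depend on $k$. Put
\begin{gather*}
T_i(X)=\sum_{k=0}^\infty c_{ik}X^{e_iq^k}\in\mathcal R[[X]],\qquad s_i(X)=y_i-T_i(X)\in\mathcal R_\infty[[X]].
\end{gather*}
Taking $z=1$ in \eqref{tail}, we see that the value of $s_i$ at $x=\pi_n$, $X=1/D_n$ is $S_i(n)$. By \eqref{hb}, there is a constant $C$, independent of $k$ and $n$, such that
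\begin{gather}\label{tb}
\log\big|c_{ik}(\pi_n)D_n^{-e_iq^k}\big|\leq-e_iq^k(n-C)q^n.
\end{gather}

We claim that $X,T_1,\dots,T_m$ are algebraically independent over $\mathcal R_\infty$. If not, they satisfy a non-trivial relation with coefficients in $\mathcal B_\infty$. Choose $n$ so large that the relation remains non-trivial at $x=\pi_n$. Since no denominator of a $c_{ik}$ vanishes there, we may specialize each coefficient of the resulting identity of power series in $X$. We then substitute $X=z^{q^n}/D_n$. By \eqref{tail}, $T_i$ becomes $f_i(z)$ minus a polynomial. Thus, the $f_i$ are algebraically dependent over $\C(z)$, and hence over $\Kb(z)$, contrary to hypothesis.

\medskip\noindent\emph{Step 2: the periods.}
By \eqref{om}, the matrix $\Theta$ is invertible and $L(\Omega)=L(\Theta(\pi_n))$. A non-trivial relation over $L[Z]$ between some entries of $\Theta$ can be divided by a power of $Z-\pi_n$ and then evaluated at $Z=\pi_n$, giving a non-trivial relation between their values. Consequently, the entries of $\Theta$ have transcendence degree at least $\rho$ over $L(Z)$, and hence over $\C(Z)$.

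Choose an integer $\kappa\geq0$ such that $Z^\kappa\Theta(Z)^{-1}$ has entries in $L[[Z]]$, and put
\begin{gather*}
W(Z)=Z^\kappa\,\Omega\,\Theta(Z)^{-1}.
\end{gather*}
Over $\C(Z)$, the entries of $W$ and of $\Theta$ generate the same field. We may therefore select entries $w_1,\dots,w_\rho$ of $W$ that are algebraically independent over $\C(Z)$. They are convergent power series, whose coefficients are $L$-linear combinations of the entries of $\Omega$. By \eqref{om},
\begin{gather}\label{wv}
W(\pi_n)=\pi_n^\kappa A_n.
\end{gather}

The series $Z,w_1,\dots,w_\rho$ remain algebraically independent over $\mathcal R_\infty$. Moreover, the rings $\mathcal R_\infty[[X]]$ and $\mathcal R_\infty[[Z]]$ are linearly disjoint over $\mathcal R_\infty$ inside $\mathcal R_\infty[[X,Z]]$. Together with Step~1, this shows that the $M=m+\rho+2$ series
\begin{gather}\label{ser}
X,\quad Z,\quad s_1(X),\dots,s_m(X),\quad w_1(Z),\dots,w_\rho(Z)
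\end{gather}
are algebraically independent over $\mathcal R_\infty$.

\medskip\noindent\emph{Step 3: a sequence of algebraic points.}
We now specialize $X$ and $Z$ to numbers of comparable size. For $j\to\infty$, let
\begin{gather*}
n_j=\nu\big\lfloor\sqrt2\,Q^j\big\rfloor,\qquad \ell_j=n_jq^{n_j},\qquad
x_j=\pi_{n_j},\qquad X_j=1/D_{n_j},\qquad Z_j=\pi_{n_j+\nu j}.
\end{gather*}
Then $q^{n_j}=o(\ell_j)$ and $q^{n_j+\nu j}=O(\ell_j)$. Furthermore,
\begin{gather}\label{sz}
\log|X_j|=-\ell_j,\qquad \log|Z_j|=-(\omega+o(1))\ell_j,\qquad \omega=-\frac{\log|\pi|}{\nu\sqrt2}.
\end{gather}
The number $\omega$ is positive, and it is irrational because $\log|\pi|$ is rational. The values of the series \eqref{ser} at $(x_j,X_j,Z_j)$ form the point
\begin{gather*}
\zeta_j=\big(X_j,Z_j,S_1(n_j),\dots,S_m(n_j),w_1(Z_j),\dots,w_\rho(Z_j)\big).
\end{gather*}
By \eqref{hb} and \eqref{wv}, this point lies in $L^M$, and there is a constant $C_0>0$ such that
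\begin{gather}\label{hz}
h(\zeta_j)\leq C_0\ell_j
\end{gather}
for all large $j$.

Give the monomial $X^aZ^b$ the weight $a+\omega b$. Distinct monomials have distinct weights. For a non-zero series $G$, let $\wt(G)$ be the least weight of a monomial occurring in it. Now let $P$ be a non-zero polynomial in $M$ variables over $\mathcal B$, and let $P_j$ be its specialization at $x=x_j$. By Step~2,
\begin{gather}\label{gd}
G=P(X,Z,s_1,\dots,s_m,w_1,\dots,w_\rho)\in\mathcal R_\infty[[X,Z]]
\end{gather}
is non-zero. We claim that $P_j(\zeta_j)\neq0$ for large $j$, and that
\begin{gather}\label{val}
\log|P_j(\zeta_j)|=-(\wt(G)+o(1))\ell_j.
\end{gather}

To see this, fix $B>\wt(G)$ and delete all terms of weight greater than $B$ from the series $s_i$ and $w_i$. This changes their values at $(x_j,X_j,Z_j)$ by at most $q^{-(B+o(1))\ell_j}$. For $s_i$ this follows from \eqref{tb}, and for $w_i$ from convergence and \eqref{sz}. The coordinates of $\zeta_j$ are bounded, and the coefficients of $P_j$ have absolute value at most $q^{o(\ell_j)}$. Hence,
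\begin{gather*}
\big|P_j(\zeta_j)-\tilde G(x_j,X_j,Z_j)\big|\leq q^{-(B+o(1))\ell_j},
\end{gather*}
where $\tilde G\in\mathcal R_\infty[X,Z]$ is obtained by using the truncated series in \eqref{gd}. The polynomial $\tilde G$ agrees with $G$ in weights up to $B$. By \eqref{bs} and \eqref{sz}, each of its finitely many non-zero terms $u(x)X^aZ^b$ has absolute value $q^{-(a+\omega b+o(1))\ell_j}$ at $(x_j,X_j,Z_j)$. The unique term of weight $\wt(G)$ thus dominates both the other terms and the error. This proves \eqref{val}.

\medskip\noindent\emph{Step 4: the auxiliary polynomial.}
Let $V_d\subset\C$ be the $L$-span of the monomials of degree at most $d$ in the numbers $y_i$ and the entries of $\Omega$. The Hilbert function of a finitely generated domain grows like $d$ to the power of its transcendence degree, so \eqref{ass} gives
\begin{gather*}
\dim_LV_d=O\big(d^{m+\rho-1}\big)=O\big(d^{M-3}\big).
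\end{gather*}
If $P$ has coefficients in $\mathcal R$ and total degree at most $d$, then each coefficient of the series \eqref{gd} lies in the $\mathcal R$-span of $V_d$, and depends $\mathcal R$-linearly on $P$. There are $O(d^2)$ monomials $X^aZ^b$ of weight at most $2C_0d$. The vanishing of their coefficients therefore amounts to $O\big(d^{M-1}\big)$ linear equations over $\mathcal R$ for the $\binom{d+M}{M}$ coefficients of $P$. We fix $d$ so large that there is a non-zero solution. After clearing denominators, we obtain a non-zero polynomial $P$ over $\mathcal B$ with
\begin{gather*}
\deg P\leq d,\qquad \wt(G)>2C_0d.
\end{gather*}

By Step~3, $P_j(\zeta_j)$ is a non-zero element of $L$ for large $j$. Combining \eqref{hp}, \eqref{liou}, \eqref{bh} and \eqref{hz}, we find that
\begin{gather*}
\log|P_j(\zeta_j)|\geq-h(P_j)-d\,h(\zeta_j)\geq-(C_0d+o(1))\ell_j.
\end{gather*}
This contradicts \eqref{val}.
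\end{proof}

\section{Applications to hypergeometric functions}\label{app}

\subsection{Overview}

Suppose that a function has the form
\begin{gather}\label{form}
F(z)=\sum_{n=0}^\infty\frac{H(n)}{D_n^e}\,z^{q^n},
\end{gather}
with $H$ a rational sequence, and let $\alpha\in\Kb$. The sequence $H(n)\alpha^{q^n}$ is again rational. If $e\geq1$, then $F(\alpha z^e)$ is an $E$-series whose value at $z=1$ is $F(\alpha)$. Theorem~\ref{mt} thus describes all relations between any finite collection of such values. If $e=0$ and the series converges at $\alpha$, then $F(\alpha)\in\cP$.

For a single $E$-series that is not a polynomial, \eqref{np} shows that the ideal in Theorem~\ref{mt} is zero. This gives the following result.

\begin{Corollary}\label{tc}
Let $F$ be as in \eqref{form}, with $e\geq1$ and $H(n)\neq0$ for infinitely many $n$. Then $F(\alpha)\notin\cP$ for every non-zero $\alpha\in\Kb$.
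\end{Corollary}

We will see that both of Thakur's families have the form \eqref{form}, with $e=s+1-r$.

\subsection{Series of the first kind}\label{first}

Since $(a)_n=D_n\prod_{i=1}^{a-1}(\ta_n-\ta_{-i})$, the function \eqref{hyp} can be written as
\begin{gather}\label{rf}
{}_rF_s(z)=\sum_{n=0}^\infty\frac{R(\ta_n)}{D_n^{s+1-r}}\,z^{q^n},
\end{gather}
where $R$ is a non-zero rational function whose zeroes and poles in $\Kb$ are among $\ta_{-1},\ta_{-2},\dots$. The sequence $R(\ta_n)$ is rational and never vanishes, so Corollary~\ref{tc} applies.

\begin{Theorem}[transcendence at all algebraic points]\label{tt}
Let $r\leq s$, and let $a_i$ and $b_j$ be positive integers. For every non-zero $\alpha\in\Kb$, the number
\begin{gather*}
{}_rF_s(a_1,\dots,a_r;b_1,\dots,b_s;\alpha)
\end{gather*}
is transcendental over $\cP$, and in particular over $K$.
\end{Theorem}

When $K(\alpha)$ has fewer than $q$ places at infinity, transcendence over $K$ is the theorem of Thakur, Wen, Yao and Zhao \cite{twyz}. Theorem~\ref{tt} also shows that the non-zero zeroes of these functions are transcendental, and that none of the values in question has an algebraic expression in terms of gamma values.

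Next, we make Theorem~\ref{mt} explicit for this family. For positive integers $e$ and $m$, let
\begin{gather*}
G_{e,m}(z)={}_mF_{m+e-1}(\underbrace{1,\dots,1}_{m};\underbrace{2,\dots,2}_{m},\underbrace{1,\dots,1}_{e-1};z)
=\sum_{n=0}^\infty\frac{z^{q^n}}{D_n^e(\ta_n-\ta_{-1})^m}.
\end{gather*}

\begin{Theorem}[a transcendence basis]\label{bt}
Let $\mathcal A$ be a basis for $\Kb$ as a vector space over $K$. The numbers
\begin{gather}\label{basis}
G_{e,m}(\alpha),\qquad e,m\geq1,\quad p\nmid e,\quad \alpha\in\mathcal A,
\end{gather}
are algebraically independent over $\cP$. They form a transcendence basis over $\Kb$ for the field generated by the values of all entire functions \eqref{hyp} at all points of $\Kb$.
\end{Theorem}

\begin{proof}
For fixed $e$, define an operator on $\Kb(x)$ by $(\tau R)(x)=(x-\ta)^eR^{(1)}(x)$. By \eqref{ds},
\begin{gather}\label{tau}
\bigg(\frac{R(\ta_n)\alpha^{q^n}}{D_n^e}\bigg)^q=\frac{(\tau R)(\ta_{n+1})\,\alpha^{q^{n+1}}}{D_{n+1}^e}.
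\end{gather}
Let $\mathcal V$ be the $\tau$-stable space of rational functions whose finite poles are among $\ta_{-1},\ta_0,\ta_1,\dots$. It contains the functions
\begin{gather*}
R_{l,m}(x)=\tau^l\big((x-\ta_{-1})^{-m}\big)=(x-\ta_{l-1})^{-m}\prod_{i=0}^{l-1}(x-\ta_i)^e,\qquad l\geq0,\quad m\geq1.
\end{gather*}
Those with $l\geq1$ and $m\leq e$ are polynomials of degree $el-m$, one of each non-negative degree. Each of the others has a single finite pole, and every pole $\ta_i$ with $i\geq-1$ occurs exactly once with each order. Hence, the $R_{l,m}$ form a basis for $\mathcal V$.

Suppose that the numbers \eqref{basis} are algebraically dependent over $\cP$. By Theorem~\ref{mt}, a non-trivial linear combination of the series $G_{e,m}(\alpha z^e)^{p^a}$ is a polynomial. Write $p^a=p^{a_0}q^l$ with $p^{a_0}<q$. Series with different pairs $(e,a_0)$ have no power of $z$ in common, so we may assume that only one pair occurs. After extracting a $p^{a_0}$th root, we may also assume that $a_0=0$. By \eqref{tau}, the coefficient of $z^{eq^n}$ then gives
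\begin{gather*}
\sum_{\alpha\in\mathcal A}R_\alpha(\ta_n)\,\alpha^{q^n}=0
\end{gather*}
for all large $n$. Here, $R_\alpha=\sum_{l,m}c_{l,m,\alpha}R_{l,m}$, where the finitely many constants $c_{l,m,\alpha}$ are not all zero. Multiplying by a common denominator of the $R_\alpha$ turns the left-hand side into a Frobenius sum \eqref{fs}, in which the $\mu_j$ are numbers $\ta^i\alpha$. These are linearly independent over $\F_q$, so Moore's lemma shows that every $R_\alpha$ is zero. This contradicts the linear independence of the $R_{l,m}$.

To prove the second statement, let $\mathcal F$ be the algebraic closure of the field generated over $\Kb$ by \eqref{basis}. For $R\in\Kb(x)$ and $\beta\in\Kb$, write
\begin{gather*}
[R,\beta]_e=\sum_n\frac{R(\ta_n)\beta^{q^n}}{D_n^e},
\end{gather*}
where the sum is over all large $n$. This number is well defined modulo $\Kb$, and $[R,\beta]_e^q\equiv[\tau R,\beta]_e$ by \eqref{tau}. In view of \eqref{rf}, it is enough to show that $[R,\beta]_e\in\mathcal F$ whenever the finite poles of $R$ are among the $\ta_i$, $i\in\mathbb Z$.

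Assume first that $p\nmid e$. Replacing $R$ by some $\tau^lR$, we may assume that $R\in\mathcal V$. If $\beta\in\mathcal A$, the claim follows by expanding $R$ in the basis $R_{l,m}$. By additivity in $\beta$, it remains to consider $\beta=u(\ta)\alpha$, where $u\in\F_q(x)$ and $\alpha\in\mathcal A$. Then $[R,\beta]_e\equiv[uR,\alpha]_e$. If $v\in\F_q[x]$ is the denominator of $u$, the space $v^{-1}\mathcal V$ is $\tau$-stable and contains $\mathcal V$ with finite codimension. Hence, some non-trivial combination $\sum_lc_l\tau^l(uR)$ lies in $\mathcal V$. It follows that $\sum_lc_l[R,\beta]_e^{q^l}\in\mathcal F$, and so $[R,\beta]_e\in\mathcal F$.

In general, let $e=e_0p^a$ with $p\nmid e_0$. Write $R=U/V^{p^a}$, where $U=\sum_iu_ix^i$ and $V$ are polynomials and the zeroes of $V$ are poles of $R$. Then
\begin{gather*}
[R,\beta]_e^{1/p^a}\equiv\sum_iu_i^{1/p^a}\big[1/V,(\ta^i\beta)^{1/p^a}\big]_{e_0},
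\end{gather*}
which lies in $\mathcal F$ by the previous case.
\end{proof}

Since $\exp_C(z)=z+G_{1,1}(z)^q$, the case $e=m=1$ of Theorem~\ref{bt} concerns the Carlitz exponential. Papanikolas \cite{p} proved that numbers $\lambda_j\in\C$ with $\exp_C(\lambda_j)\in\Kb$ are algebraically independent over $\Kb$ if they are linearly independent over $K$. As these numbers lie in $\cP$, the two results combine as follows.

\begin{Corollary}\label{lw}
Let $\alpha_1,\dots,\alpha_m\in\Kb$ be linearly independent over $K$. Let $\lambda_1,\dots,\lambda_l\in\C$ be linearly independent over $K$, with $\exp_C(\lambda_j)\in\Kb$. Then
\begin{gather*}
\exp_C(\alpha_1),\dots,\exp_C(\alpha_m),\ \lambda_1,\dots,\lambda_l
\end{gather*}
are algebraically independent over $\Kb$.
\end{Corollary}

The case $l=0$ of Corollary~\ref{lw} is due to Thiery \cite{th}, and the case $m=0$ is the theorem of Papanikolas. The algebraic independence of $\exp_C(1)$ and the Carlitz period was proved by Denis \cite{d1} for $q\geq3$.

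\subsection{Series of the second kind}\label{second}

Thakur's second family \cite{t1,t2}, which we denote ${}_r\mathcal F_s$, has parameters in characteristic $p$. It is defined by \eqref{hyp}, with $(a)_n$ replaced by the Carlitz polynomial
\begin{gather*}
e_n(a)=\prod_{g\in\F_q[\ta],\ \deg g<n}(a-g).
\end{gather*}
We take the parameters in $K\setminus\F_q[\ta]$, so that no factor vanishes. The following lemma is a weak form of Anderson's soliton formula \cite{a}, see also \cite{abp}. We include a short proof.

\begin{Lemma}\label{sl}
For $a\in K$, the sequence $e_n(a)/D_n$ agrees with a Frobenius sum for all large $n$.
\end{Lemma}

\begin{proof}
By a formula of Carlitz \cite[Section~3.1]{g}, the polynomial $B_n(a)=e_n(a)/D_n$ is the divided difference
\begin{gather*}
B_n(a)=\sum_{i=0}^n\frac{a^{q^i}}{\prod_{j=0,\,j\neq i}^n(\ta_i-\ta_j)}.
\end{gather*}
It is $\F_q$-linear and satisfies $B_n(\ta a)=\ta_nB_n(a)+B_{n-1}(a)$ for $n\geq1$. It also vanishes on polynomials in $\ta$ of degree less than $n$. It therefore suffices to treat the entries of the column vectors
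\begin{gather*}
v_n=\big(B_n(\ta^j/g)\big)_{0\leq j<d},
\end{gather*}
where $g\in\F_q[\ta]$ has degree $d\geq1$. Modulo $\F_q$, multiplication by $\ta$ acts on the fractions $\ta^j/g$ through a matrix $N$ over $\F_q$. This gives $v_{n-1}=(N-\ta_n)v_n$ for $n\geq1$.

By Lang's theorem \cite{l1}, the map $\Lambda\mapsto\Lambda\big(\Lambda^{(1)}\big)^{-1}$ is surjective on $\mathrm{GL}_d(\Kb)$. Hence, there is an invertible matrix with $\Lambda=(N-\ta_1)\Lambda^{(1)}$. Then $\Lambda^{(n-1)}=(N-\ta_n)\Lambda^{(n)}$, so $\big(\Lambda^{(n)}\big)^{-1}v_n$ is independent of $n$. Thus $v_n=\Lambda^{(n)}\Lambda^{-1}v_0$, and the entries of this vector are Frobenius sums.
\end{proof}

By Lemma~\ref{sl}, ${}_r\mathcal F_s$ has the form \eqref{form} with $e=s+1-r$, and all its coefficients $H(n)$ are non-zero. Corollary~\ref{tc} and Theorem~\ref{mt} now give our final result.

\begin{Theorem}[series of both kinds]
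Let $r\leq s$ and $a_i,b_j\in K\setminus\F_q[\ta]$. For every non-zero $\alpha\in\Kb$, the number
\begin{gather*}
{}_r\mathcal F_s(a_1,\dots,a_r;b_1,\dots,b_s;\alpha)
\end{gather*}
is transcendental over $\cP$. More generally, let each of $F_1,\dots,F_m$ be a series of this type or an entire series \eqref{hyp}, and let $e_i$ be the value of $s+1-r$ for $F_i$. Then, for all $\alpha_1,\dots,\alpha_m\in\Kb$,
\begin{gather*}
\trdeg_{\cP}\cP\big(F_1(\alpha_1),\dots,F_m(\alpha_m)\big)
=\trdeg_{\Kb(z)}\Kb\big(z,F_1(\alpha_1z^{e_1}),\dots,F_m(\alpha_mz^{e_m})\big).
\end{gather*}
\end{Theorem}

\end{document}
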